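\documentclass[12pt,fleqn,a4paper]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}{Theorem}[section]
\newcommand{\bra}{\langle}
\newcommand{\ket}{\rangle}
\newcommand{\ffi}{\varphi}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ep}{\hfill$\blacksquare$}
\def\R{{\mathbb R}}
\def\T{{\mathbb T}}
\def\Z{{\mathbb Z}}
\def\N{{\mathbb N}}
\def\C{{\mathbb C}}
\def\E{{\mathbb E}}
\def\I{{\mathcal I}}

\begin{document}

\title{Absence of Normal Diffusion for Random Unitary Operators in Two Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $U_\omega=D_\omega S$, where $D_\omega$ is a diagonal matrix of i.i.d.
phases with bounded density and $S$ is any spatially homogeneous unitary
operator on the lattice. We prove that in dimension two the averaged position
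distribution at time $t$, rescaled by $\sqrt t$, cannot converge to a
non-degenerate Gaussian in any range of quasi-energies. No small parameter and
no time reversal symmetry is assumed. The result covers the unitary Anderson
model at all couplings, the Chalker--Coddington model including its critical
point, and lattice Schr\"odinger operators with magnetic field or spin-orbit
coupling. It follows from an entropy estimate, valid in every dimension $d$,
which shows that recurrent motion on the scale $t^{1/d}$ forces multifractality.
\end{abstract}

\section{Introduction}

The unitary Anderson model $U_\omega=D_\omega S$ on $l^2(\Z^d)$ was introduced
by Joye \cite{j}, who proved that its spectrum is pure point when $S$ is close
to the identity. Dynamical localization was obtained in \cite{hjs} for $d=1$
and, for $d\geq2$, at large disorder and near band edges. Perturbative results
of the same kind hold for the Chalker--Coddington model of the quantum Hall
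effect \cite{cc}, \cite{abj} and for scattering quantum walks \cite{jsw}.

Outside such regimes, the basic prediction is that of Abrahams, Anderson,
Licciardello and Ramakrishnan \cite{aalr}: there is no quantum diffusion in two
dimensions, however weak the disorder. This concerns infinite times, since
diffusion does occur on long but finite time scales \cite{bdh}, \cite{ly}. In
dimension three, a proof of a Gaussian limit at fixed weak disorder is proposed
in \cite{ga}.

For the real Anderson model on $\Z^2$ with uniformly distributed potential, the
recent preprint \cite{o} gives a proof of pure point spectrum at every
disorder, which is much more than absence of diffusion. That argument uses the
symmetry of scattering matrices, i.e. time reversal invariance, which the two
unitary models above lack. Without this symmetry, one cannot in general deduce
the prediction from localization, because dynamical localization fails at some
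energies in quantum Hall systems \cite{gks}, \cite{prr}. At these energies the
mean square displacement is even expected to grow linearly in time. Chalker and
Daniell \cite{cd} found numerically that the motion is nevertheless not
governed by a heat equation: density correlations have a power singularity at
short distances. This is attributed to multifractality of the eigenfunctions,
see \cite{w}, \cite{ch}, \cite{hs}.

We show here that normal diffusion, in the sense of a non-degenerate Gaussian
limit on the scale $\sqrt t$, is impossible in two dimensions for all these
lattice models and all values of their parameters. This is Theorem
\ref{nodiff}. The reason is the one seen in \cite{cd}. In dimension $d$, a
limiting profile on the scale $t^{1/d}$ which is bounded below near the origin
must have a power singularity there (Theorem \ref{prof}), and the local density
of states is then multifractal (Theorem \ref{multi}). Recall that $t^{1/d}$ is
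also the scale which scaling theory predicts at an Anderson transition.

The general inequalities between spectral and transport exponents \cite{gu},
\cite{la}, \cite{kl} do not decide the question, as they allow spreading like
$t^{1/d}$. It is also well known that planar diffusion would make the time
spent near the origin diverge logarithmically, which is not contradictory by
itself. We prove that this divergence cannot be merely logarithmic. Once the
time spent per site exceeds a fixed constant, the local density of states gains
a definite amount of entropy. The gains on different scales add up, and the
time spent per site must then grow like a power.

\section{The Model and Main Results}\label{mod}

We work on $l^2(\Z^d)\otimes\C^n$, $n<\infty$. The letter $\ffi$ denotes a
vector of the canonical basis, $\chi_Q$ is the projection on the sites of
$Q\subset\Z^d$, and $\chi_x=\chi_{\{x\}}$. We write $|x|=\max_i|x_i|$, denote
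the Hilbert--Schmidt norm by $\|\cdot\|_2$ and identify $\T$ with $[0,2\pi[$.
Let
\begin{equation}
U=U_\omega=D_\omega S,\qquad D_\omega\ffi=e^{-i\theta_\ffi(\omega)}\ffi .
\end{equation}
The following hypotheses are in force throughout.

\medskip\noindent
{\bf H1.} The phases $\theta_\ffi$ are i.i.d. with law $\tau(\theta)d\theta$,
where $\tau\in L^\infty$.

\smallskip\noindent
{\bf H2.} The unitary $S$ is deterministic, or random and independent of the
phases. Each lattice translate of $S$ has the same law as $S$, up to
conjugation by a deterministic diagonal unitary.

\medskip
The unitary Anderson model of \cite{j} and the Chalker--Coddington model have a
matrix $S$ of period two, so they satisfy H2 once the sites are grouped in
cells of $n=2^d$ elements. We require no band structure.

The results also hold in the following {\it self-adjoint case}. Let $H=H_0+V$,
where $V$ is diagonal with i.i.d. entries $V_\ffi$ of bounded density $\tau$,
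and $H_0$ is a bounded self-adjoint operator with the independence and
homogeneity properties of H2. This allows constant or random magnetic fields
and spin-orbit terms. Put $U=e^{-iH}$ and let $P(I)$, for $I\subset[0,2\pi[$,
be the spectral projection of $-H$ on $I$. Any bounded range of energies is
covered after a change of the origin and unit of energy.

In the unitary case, $P$ is the spectral family of
$U=\int_\T e^{i\alpha}dP(\alpha)$. In both cases, the density of states is the
measure $\kappa(I)=\E\tr\chi_0P(I)$, of mass at most $n$. For a Borel set
$J\subset\T$ and $t\in\N$, let
\begin{equation}
p_t^J(x)=\E\,\|\chi_xU^tP(J)\chi_0\|_2^2,\qquad
F_t^J=\sum_{x\in\Z^d}p_t^J(x)\,\delta_{x/t^{1/d}}\quad(t\geq1).
\end{equation}
Thus $p_t^J$ is the averaged position distribution of a particle released at
the origin with quasi-energy in $J$. Its mass is $\kappa(J)$. Weak convergence
of measures is meant against bounded continuous functions, and
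${\cal N}_\Sigma$ is the centered Gaussian law of covariance $\Sigma$.

\begin{thm}\label{nodiff}
Let $d=2$. Let $J_0\subset\T$ be a Borel set and $\Sigma$ a measurable map from
$J_0$ to the non-negative real $2\times2$ matrices. Assume that for every Borel
set $J\subset J_0$,
\begin{equation}\label{clt}
\lim_{t\to\infty}F_t^J=\int_J{\cal N}_{\Sigma(\alpha)}\,d\kappa(\alpha)
\qquad\mbox{weakly.}
\end{equation}
Then $\det\Sigma(\alpha)=0$ for $\kappa$-almost every $\alpha\in J_0$.
\end{thm}
{\bf Remarks:}\\
i) In particular, a scalar diffusion coefficient in (\ref{clt}) must vanish.\\
ii) Suppose $J_0$ is an open arc and the central limit theorem holds almost
surely, or in probability, for the states $f(U)\ffi$ with
$f\in C_c^\infty(J_0)$, with a deterministic covariance $\Sigma(\alpha)$. This
is the form it takes in \cite{ga}. Taking expectations gives (\ref{clt}) with
$f(U)$ in place of $P(J)$ and the weight $|f|^2$ on the right. Both sides are
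continuous in $f\in L^2(\kappa)$ for the total variation norm, uniformly in
$t$, so (\ref{clt}) follows and the Theorem applies.

\medskip
From now on $d\geq1$ is arbitrary. We fix $J$ with $\kappa(J)>0$ and drop it
from $p_t^J$ and $F_t^J$. We need the constants
\begin{equation}\label{const}
b=2^d,\qquad a=22^3\left(n\pi^2\|\tau\|_\infty+3\right)^3,\qquad N_*=7(a+1).
\end{equation}

\begin{thm}\label{prof}
Assume that $F_t\to F$ weakly or, more generally, that there is a sequence of
times $T\to\infty$ along which $F_{\lfloor sT\rfloor}\to F$ weakly for every
$s>0$. Then either
\begin{equation}\label{alt1}
\int|x|^{-d}\,dF(x)\leq4^dN_*,
\end{equation}
or there exists $\varepsilon\in\,]0,d[$ such that
\begin{equation}\label{alt2}
\int|x|^{-d+\varepsilon}\,dF(x)=\infty .
\end{equation}
In particular, $F$ cannot have a density which is bounded above and away from
zero near the origin.
\end{thm}

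The last result assumes no limit. Let $Q_j=\{0,\dots,2^j-1\}^d$, which has
$b^j$ sites, and $w(x)=\prod_i\max(1-|x_i|,0)$. By homogeneity,
\begin{equation}\label{rj}
r_j(t):=b^{-j}\,\E\,\|\chi_{Q_j}U^tP(J)\chi_{Q_j}\|_2^2
=\sum_xw(2^{-j}x)\,p_t(x).
\end{equation}
For a particle started at a random site of $Q_j$, the mean time spent per site
of $Q_j$ before time $b^l$ is
\begin{equation}
N(j,l)=b^{-j}\sum_{0\leq t<b^l}r_j(t),\qquad j,l\in\N .
\end{equation}
We set $\underline N(k)=\liminf_{j\to\infty}N(j,j+k)$. For a planar random
walk, the analogous quantity grows linearly in $k$.

Let $\I_l$ be the partition of $[0,2\pi[$ into $b^l$ equal half-open arcs, and
\begin{equation}
A(Q,I)=\chi_QP(I\cap J)\chi_Q,\qquad\mu(Q,I)=\tr A(Q,I).
\end{equation}
The local density of states at spatial resolution $2^j$ and spectral resolution
$2\pi b^{-l}$ is
\begin{equation}
\rho_{j,l}(\omega,\alpha)=b^{l-j}\mu(Q_j,I),\qquad\alpha\in I\in\I_l .
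\end{equation}
With the notation $\bra f\ket=\E\int_\T f\,d\alpha/2\pi$, we have
$\bra\rho_{j,l}\ket=\kappa(J)$.

\begin{thm}\label{multi}
Assume that $\underline N(k)>N_*$ for some $k\geq1$. Then there exist
$\gamma,c>0$ with the following properties.\\
a) For all large $l$ and $T$, and all $q>1$,
\begin{equation}
\bra\rho_{0,l}^q\ket\geq\kappa(J)\,b^{\gamma(q-1)l},\qquad
\sum_{0\leq t<T}p_t(0)\geq c\,T^\gamma .
\end{equation}
b) There is a random Borel set $Z_\omega\subset\T$ of Hausdorff dimension at
most $1-\gamma$ such that $\E\,\mu(\{0\},Z_\omega)>0$.\\
c) If the family $(F_t)_{t\geq1}$ is tight, then
$\underline N(k')\geq c\,b^{\gamma k'}$ for all large $k'$.\\
The assumption holds whenever $F_t\to F$ weakly and (\ref{alt1}) fails.
\end{thm}
{\bf Remarks:}\\
i) Both alternatives of Theorem \ref{prof} occur. The shift on $\Z$ gives
$F=\kappa(J)\delta_1$, and localization gives $F=\kappa(J)\delta_0$.\\
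ii) For $d=2$, part c) also excludes two-sided Gaussian bounds on $p_t$ on the
diffusive scale, since these give tightness and $\underline N(k)\asymp k$.\\
iii) We prove neither localization nor absence of absolutely continuous
spectrum for $d=2$. We do not exclude spreading faster than $\sqrt t$, which is
in fact expected, by a logarithmic factor, with spin-orbit coupling \cite{hln}.
At a critical point, the assumption of Theorem \ref{multi} is predicted by
scaling theory, but we do not verify it.

\medskip
Section \ref{rank} contains the only use of the independence of the phases. The
entropy argument is given in Section \ref{ent}, and the Theorems are deduced in
Section \ref{abs}. Two Lemmas of Fourier analysis are proved in the Appendix.

\section{Rank One Perturbations}\label{rank}

We need three moments of $\mu(Q,I)$. The bound below is an infinite volume
version of the estimates of Wegner and Minami \cite{m}. The proof follows the
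idea of Combes, Germinet and Klein \cite{cgk}.

\begin{lem}\label{mom}
Let $Q$ be finite and $I\in\I_l$, with $T=b^l\geq|Q|$. Then
\begin{equation}\label{weg}
\E\,\mu(Q,I)^q\leq a\,|Q|/T,\qquad q=1,2,3.
\end{equation}
Consequently, for all $j,k\geq0$,
\begin{equation}\label{rhomom}
\bra\rho_{j,j}^2\ket\leq a,\qquad\bra\rho_{j,j+k}^3\ket\leq a\,b^{2k}.
\end{equation}
\end{lem}
{\bf Proof:} Let $\alpha_0$ be the center of $I$. In the unitary case, set
\begin{equation}
\Psi=\frac1{2T}\operatorname{Re}\frac{U+z}{U-z}
=\frac1{2T}\int_\T\frac{1-|z|^2}{|e^{i\alpha}-z|^2}\,dP(\alpha),
\qquad z=(1-T^{-1})e^{i\alpha_0}.
\end{equation}
Since $|e^{i\alpha}-z|^2\leq(1+\pi^2)/T^2$ on $I$, we have
\begin{equation}\label{psi1}
P(I)/22\leq\Psi\leq1 .
\end{equation}
For $m\geq1$, $\bra\ffi|U^m\ffi\ket$ is a polynomial in $e^{-i\theta_\ffi}$
without constant term. The expansion
$(U+z)(U-z)^{-1}=1+2\sum_{m\geq1}z^mU^{-m}$ therefore gives
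$\int_\T\bra\ffi|\Psi\ffi\ket\,d\theta_\ffi=\pi/T$. Denoting by $\E_\ffi$ the
expectation over the single variable attached to $\ffi$, we get
\begin{equation}\label{psi2}
\E_\ffi\bra\ffi|\Psi\ffi\ket\leq\pi^2\|\tau\|_\infty/T .
\end{equation}
In the self-adjoint case, set
$\Psi=\eta\operatorname{Im}(H+\alpha_0-i\eta)^{-1}$ with $\eta=\pi/T$. Then
(\ref{psi1}) is clear. The diagonal element of this resolvent at $\ffi$ is
$(V_\ffi-\zeta)^{-1}$, where $\zeta$ does not depend on $V_\ffi$ and
$\operatorname{Im}\zeta>0$. Its imaginary part has integral $\pi$ in $V_\ffi$,
so (\ref{psi2}) holds as well.

Let $Y=\tr\chi_Q\Psi$, and let $Y_\ffi$ be the supremum of $Y$ over the
variable attached to $\ffi$, the others being fixed. Changing this variable is
a rank one perturbation of $U$ in the unitary case, and of $H$ in the
self-adjoint case. It changes $\Psi$ by an operator of rank at most two and
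norm at most one. Hence $Y\leq Y_\ffi\leq Y+2$. With
$\lambda=n\pi^2\|\tau\|_\infty|Q|/T$ and $q\geq0$, (\ref{psi2}) yields
\begin{equation}
\E\,Y^{q+1}\leq\sum_{\ffi\in\operatorname{Ran}\chi_Q}
\E\left(\bra\ffi|\Psi\ffi\ket\,Y_\ffi^q\right)\leq\lambda\,\E(Y+2)^q .
\end{equation}
Thus $\E Y\leq\lambda$, $\E Y^2\leq\lambda(\lambda+2)$ and
$\E Y^3\leq\lambda(\lambda+3)^2$. As $\mu(Q,I)\leq22Y$ and $|Q|\leq T$, this
proves (\ref{weg}). Finally, $\bra\rho_{j,j+k}^q\ket\leq b^{qk}\,a\,b^{-k}$ for
$q=2,3$.\ep

\section{Entropy Estimates}\label{ent}

We first express $N(j,l)$ in spectral terms. Define
\begin{equation}
\nu_j(I\times I')=b^{-j}\,\E\tr A(Q_j,I)A(Q_j,I').
\end{equation}
The trace is a finite sum of products of complex measures, and it is
non-negative because the two matrices are. So $\nu_j$ extends to a symmetric
positive measure on $\T^2$. From $0\leq A\leq1$ and (\ref{rj}),
\begin{equation}\label{nu}
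\nu_j(I\times\T)\leq\kappa(I\cap J),\qquad
r_j(t)=\int\cos\big(t(\alpha-\alpha')\big)\,d\nu_j(\alpha,\alpha').
\end{equation}
Its mass on the diagonal blocks of $\I_l$ is denoted by
\begin{equation}
M(j,l)=\sum_{I\in\I_l}\nu_j(I\times I).
\end{equation}

\begin{lem}\label{fejer}
For $j\geq0$ and $l\geq1$,
\begin{equation}\label{NM}
\pi^{-2}\,b^{l-j}M(j,l)\leq N(j,l)\leq7\,b^{l-j}M(j,l).
\end{equation}
\end{lem}

The next Lemma says that if the particle rarely leaves $Q_j$ before time
$b^{l'}$, then $\chi_{Q_j}$ almost commutes with the spectral projections on
arcs much longer than $b^{-l'}$.

\begin{lem}\label{conf}
Let $0\leq l<l'$, and assume that $b^{j-l'}N(j,l')\geq\kappa(J)-\delta$. Then
\begin{equation}
\kappa(J)-M(j,l)\leq2\delta+2a\,b^{l-l'}.
\end{equation}
\end{lem}

Both proofs are in the Appendix. Since $\tr A^2\leq(\tr A)^2$ for $A\geq0$, and
$(\tr A)^2\leq n\tr A^2$ when $A$ has size $n$, (\ref{NM}) gives
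\begin{equation}\label{Nrho}
N(j,l)\leq7\,\bra\rho_{j,l}^2\ket,\qquad
N(0,l)\geq\bra\rho_{0,l}^2\ket/(n\pi^2).
\end{equation}

We now introduce the entropy, relative to the uniform measure, and its
increments:
\begin{equation}
h(j,l)=\bra\rho_{j,l}\ln\rho_{j,l}\ket,\qquad
\Delta_j(l,l')=h(j,l')-h(j,l)\quad(l\leq l').
\end{equation}
They are finite, as $0\leq\rho_{j,l}\leq nb^l$. For each $\omega$,
$\rho_{j,l}$ is obtained by averaging $\rho_{j,l'}$ over the arcs of $\I_l$.
Hence $\Delta_j(l,l')\geq0$ by Jensen's inequality, and
\begin{equation}\label{delta}
\Delta_j(l,l')=b^{-j}\,\E\sum_{I'\in\I_{l'}}\mu(Q_j,I')
\ln\frac{b^{l'-l}\mu(Q_j,I')}{\mu(Q_j,I)} .
\end{equation}
Here $I$ is the arc of $\I_l$ containing $I'$, and terms with $\mu(Q_j,I')=0$
are omitted. Entropy gained in a large cube is inherited by the smaller ones:

\begin{lem}[Monotonicity]\label{mono}
$\Delta_j(l,l')$ is non-increasing in $j$.
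\end{lem}
{\bf Proof:} The cube $Q_{j+1}$ is the disjoint union of $b$ translates of
$Q_j$, and $\mu(Q,I)$ is additive in $Q$. Apply the log-sum inequality
\begin{equation}
\Big(\sum_su_s\Big)\ln\frac{\sum_su_s}{\sum_sv_s}\leq\sum_su_s\ln\frac{u_s}{v_s}
\end{equation}
to each term of (\ref{delta}) for $Q_{j+1}$, with $s$ running over these
translates. By homogeneity, the $b$ translates contribute equally to the
expectation. This gives $\Delta_{j+1}(l,l')\leq\Delta_j(l,l')$.\ep

\begin{lem}[Gain on one scale]\label{gain}
Let $k\geq1$. If $N(j,j+k)\geq N_*$, then
\begin{equation}
\Delta_j(j,j+k)\geq\Delta_*:=\frac1{4a\,b^{2k}} .
\end{equation}
\end{lem}
{\bf Proof:} Let $f=\rho_{j,j+k}$, $g=\rho_{j,j}$ and $G=\max(f,g)$. By
(\ref{Nrho}) and (\ref{rhomom}), $\bra f^2\ket\geq a+1$ and
$\bra g^2\ket\leq a$. As $g$ is a conditional expectation of $f$,
\begin{equation}
\bra(f-g)^2\ket=\bra f^2\ket-\bra g^2\ket\geq1,\qquad
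\bra G^3\ket\leq2\bra f^3\ket\leq2a\,b^{2k}.
\end{equation}
Where $g=0$, also $f=0$. Elsewhere, Taylor's formula gives
$f\ln(f/g)-f+g\geq(f-g)^2/(2G)$, and the left side has mean $\Delta_j(j,j+k)$.
By the Cauchy--Schwarz inequality and $|f-g|\leq G$,
\begin{equation}
1\leq\bra(f-g)^2\ket^2\leq\Big\bra\frac{(f-g)^2}{G}\Big\ket\,\bra G^3\ket
\leq4a\,b^{2k}\,\Delta_j(j,j+k),
\end{equation}
as claimed.\ep

\medskip
We now add these gains and convert their sum back into a bound on $N$. Given
$k\geq1$, set
\begin{equation}\label{beta}
\beta=\frac{\Delta_*}{2k\ln b},\qquad\gamma=\frac{\beta}{2n}\in\,]0,1[,
\end{equation}
and fix an integer $i_0\geq1$ such that $a\,b^{-i_0}\leq\beta/32$.

\begin{prop}\label{key}
Let $j\geq0$ and $k,m\geq1$. Assume that
\begin{equation}\label{rec}
N(j',j'+k)\geq N_*\qquad\mbox{for }\ j'=j,\ j+k,\ \dots,\ j+(m-1)k .
\end{equation}
Then
\begin{equation}\label{sum}
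\Delta_j(j,j+mk)\geq m\Delta_* .
\end{equation}
Assume moreover that for some integer $i\geq0$ with $i+i_0\leq\min(j,mk)$,
\begin{equation}\label{tight}
b^iN(j,j-i)\geq\kappa(J)-\beta/32 .
\end{equation}
Then
\begin{equation}\label{power}
N(j,j+mk)\geq\frac{\beta}{16\pi^2}\,b^{-i-i_0}\,b^{\gamma mk}.
\end{equation}
\end{prop}
{\bf Proof:} With $j'$ running over the values in (\ref{rec}), Lemmas
\ref{mono} and \ref{gain} give
\begin{equation}
\Delta_j(j,j+mk)=\sum_{j'}\Delta_j(j',j'+k)
\geq\sum_{j'}\Delta_{j'}(j',j'+k)\geq m\Delta_* .
\end{equation}

For the second part, let $l=j-i-i_0$, $l'=j+mk$ and $L=b^{l'-l}$. Then
$\ln L\leq2mk\ln b$. Since the increments of $h$ are non-negative,
\begin{equation}\label{big}
\Delta_j(l,l')\geq m\Delta_*\geq\beta\ln L .
\end{equation}
For $I'\in\I_{l'}$, contained in $I\in\I_l$, write $A'=A(Q_j,I')$ and
$A=A(Q_j,I)$, and set
\begin{equation}
u=\tr A',\qquad v=\tr A'A\in[0,u],\qquad X=Lu/\tr A\in[0,L].
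\end{equation}
Consider the measure $\sigma$ on pairs $(\omega,I')$ defined by
\begin{equation}
\int f\,d\sigma=b^{-j}\,\E\sum_{I'\in\I_{l'}}u\,f(\omega,I').
\end{equation}
It is carried by $\{u>0\}$, and its mass is $\kappa(J)\leq n$.

By (\ref{delta}) and (\ref{big}), $\int\ln X\,d\sigma\geq\beta\ln L$. Since
$\ln X\leq\gamma\ln L+1_{\{X\geq L^\gamma\}}\ln L$, we obtain
\begin{equation}\label{s1}
\sigma(X\geq L^\gamma)\geq\beta-\gamma n=\beta/2 .
\end{equation}
Next, the matrices $A'$ with $I'\subset I$ add up to $A$. Lemma \ref{conf},
applied to the levels $l$ and $j-i$, and (\ref{tight}) give
\begin{equation}
\int\Big(1-\frac vu\Big)d\sigma=\kappa(J)-M(j,l)
\leq\frac\beta{16}+2a\,b^{-i_0}\leq\frac\beta8 .
\end{equation}
Therefore $\sigma(v<u/2)\leq\beta/4$. Together with (\ref{s1}), this shows that
the set ${\cal G}=\{X\geq L^\gamma,\ v\geq u/2\}$ has $\sigma$-measure at least
$\beta/4$.

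On ${\cal G}$, the Cauchy--Schwarz inequality and $\tr A^2\leq\tr A$ yield
\begin{equation}
\tr A'^2\geq\frac{v^2}{\tr A^2}\geq\frac{u^2}{4\tr A}
=\frac{uX}{4L}\geq\frac u4\,L^{\gamma-1}.
\end{equation}
Summing over $I'$ and taking the expectation, we get
$M(j,l')\geq\beta L^{\gamma-1}/16$. Since $L=b^{mk+i+i_0}$, the lower bound in
(\ref{NM}) implies (\ref{power}).\ep

\medskip\noindent
{\bf Remark:} The exponent $\gamma$ and the tolerance $\beta/32$ in
(\ref{tight}) do not depend on $i$, $j$ or $m$. Below we choose $k$ first, then
$i$, then $m$, and $j$ last.

\section{Absence of Diffusion}\label{abs}

{\bf Proof of Theorem \ref{prof}:} For $K>0$, define
\begin{equation}
\Phi(K)=\int_0^Kds\int w(s^{1/d}x)\,dF(x).
\end{equation}
Let $j=j(T)$ be the integer with $b^j\leq T<b^{j+1}$. Passing to a subsequence,
we may assume that $T/b^j\to c_0\in[1,b]$. For fixed $u,v\in\Z$ and large $T$,
\begin{equation}
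N(j+u,j+u+v)=\frac T{b^{j+u}}\int_0^{b^{j+u+v}/T}
r_{j+u}(\lfloor sT\rfloor)\,ds .
\end{equation}
By (\ref{rj}), for $t\geq1$,
\begin{equation}\label{rF}
r_j(t)=\int w\big((t/b^j)^{1/d}x\big)\,dF_t(x).
\end{equation}
As $w$ is continuous with compact support, $r_{j+u}(\lfloor sT\rfloor)$ tends
to $\int w((c_0b^{-u}s)^{1/d}x)\,dF(x)$ for each $s>0$. It is bounded by $n$.
Dominated convergence and a change of variables give
\begin{equation}\label{lim}
N(j+u,j+u+v)\longrightarrow\Phi(b^v)\qquad\mbox{for all }u,v\in\Z .
\end{equation}

Assume that (\ref{alt1}) fails. Since $w(x)\geq2^{-d}$ for $|x|\leq1/2$,
\begin{equation}\label{phiinf}
\lim_{K\to\infty}\Phi(K)\geq4^{-d}\int|x|^{-d}\,dF(x)>N_* .
\end{equation}
Fix $k\geq1$ with $\Phi(b^k)>N_*$. This determines $\beta$, $\gamma$ and $i_0$.
The mass of $F$ is $\kappa(J)$, so $\Phi(K)/K\to\kappa(J)$ as $K\to0$, and we
can fix $i\geq0$ with $b^i\Phi(b^{-i})>\kappa(J)-\beta/32$.

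Let $m\geq i+i_0$. By (\ref{lim}), the finitely many conditions (\ref{rec}) and
(\ref{tight}) hold for all large $T$ in the sequence. Letting $T\to\infty$ in
(\ref{power}), we find
\begin{equation}\label{phipow}
\Phi(b^{mk})\geq\frac\beta{16\pi^2}\,b^{-i-i_0}\,b^{\gamma mk}
\qquad\mbox{for all }m\geq i+i_0 .
\end{equation}
On the other hand, $w\leq1$ and $w(x)=0$ for $|x|\geq1$, so that
\begin{equation}
\Phi(K)\leq\int\min(K,|x|^{-d})\,dF(x)
\leq K^{\gamma/2}\int|x|^{-d+d\gamma/2}\,dF(x).
\end{equation}
This is compatible with (\ref{phipow}) only if the last integral is infinite,
which is (\ref{alt2}) with $\varepsilon=d\gamma/2$.\ep

\bigskip\noindent
{\bf Proof of Theorem \ref{nodiff}:} If the conclusion fails, there is
$\delta>0$ such that the set $J$ of those $\alpha\in J_0$ for which both
eigenvalues of $\Sigma(\alpha)$ exceed $\delta$ has $\kappa(J)>0$. For this
$J$, the right side $F$ of (\ref{clt}) has a density bounded by
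$n/(2\pi\delta)$. This density is continuous, by dominated convergence, and
positive at the origin. Thus $\int|x|^{-2}dF=\infty$, whereas
$\int|x|^{-2+\varepsilon}dF<\infty$ for every $\varepsilon\in\,]0,2[$. This
contradicts Theorem \ref{prof}.\ep

\bigskip\noindent
{\bf Proof of Theorem \ref{multi}:} Choose $j_0$ such that $N(j,j+k)\geq N_*$
for all $j\geq j_0$, and take $\beta$, $\gamma$ from (\ref{beta}). We have
$h(0,0)\geq-1$. By Lemma \ref{mono} and (\ref{sum}), for large $l$,
\begin{equation}\label{hlin}
h(0,l)\geq-1+\Delta_{j_0}(j_0,l)
\geq-1+\Big\lfloor\frac{l-j_0}k\Big\rfloor\Delta_*\geq\beta\,l\ln b .
\end{equation}

a) Jensen's inequality for the probability density $\rho_{0,l}/\kappa(J)$ gives
\begin{equation}
\bra\rho_{0,l}^q\ket\geq\kappa(J)\exp\frac{(q-1)\,h(0,l)}{\kappa(J)}
\geq\kappa(J)\,b^{\gamma(q-1)l}.
\end{equation}
Since $N(0,l)=\sum_{t<b^l}p_t(0)$, the bound on the return probability follows
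from the case $q=2$, from (\ref{Nrho}) and from monotonicity in $T$.

b) Let $Z_l=\{\alpha:\rho_{0,l}(\omega,\alpha)\geq b^{\gamma l}\}$. As
$\rho_{0,l}\leq nb^l$,
\begin{equation}
h(0,l)\leq n\gamma\,l\ln b+\ln(nb^l)\;\E\,\mu(\{0\},Z_l).
\end{equation}
With (\ref{hlin}), this gives $\E\,\mu(\{0\},Z_l)\geq\beta/4$ for large $l$.
Hence $Z_\omega=\bigcap_m\bigcup_{l\geq m}Z_l$ satisfies
$\E\,\mu(\{0\},Z_\omega)\geq\beta/4$. Because $\mu(\{0\},\T)\leq n$, the set
$Z_l$ consists of at most $nb^{(1-\gamma)l}$ arcs of length $2\pi b^{-l}$. For
$s>1-\gamma$, the series $\sum_lb^{(1-\gamma)l}b^{-sl}$ converges, so the
$s$-dimensional Hausdorff measure of $Z_\omega$ is zero.

c) By tightness, there is $i$ such that
$\int w(2^{-i}x)\,dF_t(x)\geq\kappa(J)-\beta/32$ for all $t\geq1$. By
(\ref{rF}), $r_j(t)$ obeys the same lower bound for $1\leq t<b^{j-i}$, and
$r_j(0)\to\kappa(J)$ as $j\to\infty$. So (\ref{tight}) holds for all large $j$,
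and (\ref{power}) bounds $\underline N(mk)$ from below for $m\geq i+i_0$. The
claim follows since $\underline N$ is non-decreasing.

Finally, if $F_t\to F$, then (\ref{lim}) along the sequence $T=b^j$ gives
$\underline N(k)=\Phi(b^k)$. The last assertion thus follows from
(\ref{phiinf}).\ep

\section{Appendix}

We denote by $\|\theta\|$ the distance from $\theta$ to $2\pi\Z$, and use
$|\sin(\theta/2)|\geq\|\theta\|/\pi$.

\subsection{Proof of Lemma \ref{fejer}}

Let $T=b^l$, an even integer, and consider the Fej\'er kernel
\begin{equation}
K_m(\theta)=1+2\sum_{t=1}^{m-1}\Big(1-\frac tm\Big)\cos t\theta
=\frac{\sin^2(m\theta/2)}{m\sin^2(\theta/2)} .
\end{equation}
Since $r_j(t)\geq0$, (\ref{nu}) gives
\begin{equation}
\frac12\int K_{T/2}(\alpha-\alpha')\,d\nu_j\leq\sum_{0\leq t<T}r_j(t)
\leq\int K_{2T}(\alpha-\alpha')\,d\nu_j .
\end{equation}
We have $K_{T/2}\geq0$ everywhere and $K_{T/2}(\theta)\geq2T/\pi^2$ for
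$|\theta|\leq2\pi/T$. The left side is thus at least $TM(j,l)/\pi^2$.

For the right side, label the arcs of $\I_l$ cyclically as $I_s$,
$s\in\Z/T\Z$. From $2\tr AA'\leq\tr A^2+\tr A'^2$ we get
\begin{equation}
\sum_s\nu_j(I_s\times I_{s+m})\leq M(j,l),\qquad-T/2<m\leq T/2 .
\end{equation}
For $|m|\leq1$ we use $K_{2T}\leq2T$. For $|m|\geq2$ we have
$\|\alpha-\alpha'\|\geq2\pi(|m|-1)/T$ on $I_s\times I_{s+m}$, so that
$K_{2T}\leq T/(8(|m|-1)^2)$ there. The right side is therefore at most
$(6+\pi^2/24)\,TM(j,l)\leq7\,TM(j,l)$.\ep

\subsection{Proof of Lemma \ref{conf}}

Let $T=b^{l'}$ and $W=\{(\alpha,\alpha'):\|\alpha-\alpha'\|<2\pi/T\}$. The
function $\phi(\theta)=T^{-1}\sum_{0\leq t<T}\cos t\theta$ is bounded by $1$
and by $\pi/(T\|\theta\|)$. Hence $\phi(\alpha-\alpha')\leq1/2$ outside $W$. By
the assumption and (\ref{nu}),
\begin{equation}
\kappa(J)-\delta\leq\int\phi(\alpha-\alpha')\,d\nu_j
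\leq\tfrac12\nu_j(W)+\tfrac12\kappa(J),
\end{equation}
that is, $\nu_j(W)\geq\kappa(J)-2\delta$.

If $(\alpha,\alpha')\in W$ and the two points lie in different arcs of $\I_l$,
then $\alpha$ belongs to the first or the last arc of $\I_{l'}$ inside its arc
of $\I_l$. There are $2b^l$ such small arcs $I'$. Each satisfies
$\nu_j(I'\times\T)\leq\kappa(I'\cap J)\leq a/T$, by (\ref{nu}) and by
(\ref{weg}) with $Q=\{0\}$. Consequently
$M(j,l)\geq\nu_j(W)-2a\,b^{l-l'}$, which proves the Lemma.\ep

\begin{thebibliography}{xxxxxxx}
\bibitem[AALR]{aalr} Abrahams, E., Anderson, P.W., Licciardello, D.C.,
Ramakrishnan, T.V.: Scaling theory of localization: absence of quantum
diffusion in two dimensions, {\it Phys. Rev. Lett.} {\bf 42}, 673, (1979).
\bibitem[ABJ]{abj} Asch, J., Bourget, O., Joye, A.: Dynamical localization of
the Chalker--Coddington model far from transition, {\it J. Stat. Phys.}
{\bf 147}, 194--205, (2012).
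\bibitem[BDH]{bdh} Black, A., Drogin, R., Hern\'andez, F.: Self-consistent
equations and quantum diffusion for the Anderson model, preprint, (2025).
\bibitem[C]{ch} Chalker, J.T.: Scaling and eigenfunction correlations near a
mobility edge, {\it Physica A} {\bf 167}, 253, (1990).
\bibitem[CC]{cc} Chalker, J.T., Coddington, P.D.: Percolation, quantum
tunnelling and the integer Hall effect, {\it J. Phys. C} {\bf 21}, 2665, (1988).
\bibitem[CD]{cd} Chalker, J.T., Daniell, G.J.: Scaling, diffusion, and the
integer quantized Hall effect, {\it Phys. Rev. Lett.} {\bf 61}, 593, (1988).
\bibitem[CGK]{cgk} Combes, J.-M., Germinet, F., Klein, A.: Generalized
eigenvalue-counting estimates for the Anderson model, {\it J. Stat. Phys.}
{\bf 135}, 201--216, (2009).
\bibitem[Ga]{ga} Gao, Y.: Quantum diffusion at fixed weak disorder in the
three-dimensional Anderson model, preprint, arXiv:2612.44282.
\bibitem[GKS]{gks} Germinet, F., Klein, A., Schenker, J.: Dynamical
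delocalization in random Landau Hamiltonians, {\it Ann. of Math.} {\bf 166},
215--244, (2007).
\bibitem[Gu]{gu} Guarneri, I.: Spectral properties of quantum diffusion on
discrete lattices, {\it Europhys. Lett.} {\bf 10}, 95--100, (1989).
\bibitem[HJS]{hjs} Hamza, E., Joye, A., Stolz, G.: Dynamical localization for
unitary Anderson models, {\it Math. Phys. Anal. Geom.} {\bf 12}, 381--444, (2009).
\bibitem[HLN]{hln} Hikami, S., Larkin, A.I., Nagaoka, Y.: Spin-orbit
interaction and magnetoresistance in the two dimensional random system,
{\it Prog. Theor. Phys.} {\bf 63}, 707--710, (1980).
\bibitem[HS]{hs} Huckestein, B., Schweitzer, L.: Relation between the
correlation dimensions of multifractal wave functions and spectral measures in
integer quantum Hall systems, {\it Phys. Rev. Lett.} {\bf 72}, 713, (1994).
\bibitem[J]{j} Joye, A.: Fractional moment estimates for random unitary
operators, {\it Lett. Math. Phys.} {\bf 72}, 51--64, (2005).
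\bibitem[JSW]{jsw} Joye, A., Schaefer, A., Warzel, S.: Dynamical localization
for general scattering quantum walks, preprint, arXiv:2602.12760.
\bibitem[KL]{kl} Kiselev, A., Last, Y.: Solutions, spectrum, and dynamics for
Schr\"odinger operators on infinite domains, {\it Duke Math. J.} {\bf 102},
125--150, (2000).
\bibitem[LY]{ly} Lai, X., Yang, F.: Localization lengths for two-dimensional
random band matrices: exponential lower bounds, preprint, arXiv:2609.24426.
\bibitem[L]{la} Last, Y.: Quantum dynamics and decompositions of singular
continuous spectra, {\it J. Funct. Anal.} {\bf 142}, 406--445, (1996).
\bibitem[M]{m} Minami, N.: Local fluctuation of the spectrum of a
multidimensional Anderson tight binding model, {\it Commun. Math. Phys.}
{\bf 177}, 709--725, (1996).
\bibitem[O]{o} OpenAI: Pure-point spectrum for the two-dimensional Anderson
model at every positive disorder, preprint, github.com/openai/math, (2026).
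\bibitem[PRR]{prr} Panati, G., Rojas-Molina, C., Rossi, V.: Dynamical
delocalization in disordered 2D Chern insulators, preprint, arXiv:2604.27194.
\bibitem[W]{w} Wegner, F.: Inverse participation ratio in $2+\epsilon$
dimensions, {\it Z. Phys. B} {\bf 36}, 209, (1980).
\end{thebibliography}
\end{document}
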